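# Memory–Pass Trade-offs in Planted Clique and Related Problems via Communication Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planted Clique asks whether a clique on $k$ vertices has been added to a random graph $G(n,1/2)$. A streaming algorithm can decide this with one pass and $\tilde O(n^2/k^2)$ bits of memory, while the best known lower bound for $p$ passes is $\tilde\Omega(n^2/(pk^4))$. This paper closes the gap, up to a factor $n^{o(1)}$, for all $k\le n^{1/3-\Omega(1)}$. In this range, $p$ passes and $s$ bits suffice only if $ps\ge n^{2-o(1)}/k^2$. The bound holds for every order of the edges, including random order and vertex arrival. It also gives tight exponents for planted bicliques, for adaptive linear sketches, and for approximating the clique number in vertex-arrival streams. For larger cliques, up to $k=n^{1/2-\Omega(1)}$, we prove $ps\ge n^{2-o(1)}/k^3$, which improves the known bound but leaves a factor of $k$ open.

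## 1 Introduction

Planted Clique [Jer92, Kuč95] is a standard example of an inference problem with a statistical-computational gap. A planted clique can be detected once its size is a large enough multiple of $\log n$, but the known polynomial-time tests need size of order $\sqrt n$. Proving that this gap is real is out of reach for general algorithms. It is therefore natural to ask what the problem costs in a model where unconditional lower bounds are possible.

We study algorithms that read the graph as a stream, possibly many times, with limited memory. A simple algorithm of this kind stores the subgraph induced by $O((n/k)\log n)$ vertices and searches it exhaustively. It uses $\tilde O(n^2/k^2)$ bits.

The known lower bounds are smaller by a factor of $k^2$. Rashtchian, Woodruff, Ye and Zhu [RWYZ21] proved a bound of order $n^2/k^4$ for linear sketches and adversarially ordered streams. They asked whether the sketching complexity is $n^2/k^4$, $n^2/k^2$, or in between. Garg, Hastings, Pabbaraju and Sharan [GHPS26] obtained $\tilde\Omega(n^2/(pk^4))$ for planted bicliques when whole rows arrive together, and pointed out the same gap. We show that sampling has the optimal exponent for cliques of size below $n^{1/3}$.

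### 1.1 Our Contributions

We consider algorithms that make $p$ passes with a state of $s$ bits. They may use unlimited computation and randomness.

#### 1.1.1 Planted Clique

Our main result is Theorem 1 in Section 4.

**Informal Result 1.** *Fix any order of the stream. An algorithm that detects a planted $k$-clique with constant advantage must satisfy*
$$ps\ge \frac{n^{2-o(1)}}{k^2}\quad\text{if }k\le n^{1/3-\Omega(1)},\qquad\qquad ps\ge \frac{n^{2-o(1)}}{k^3}\quad\text{if }k\le n^{1/2-\Omega(1)}.$$

For example, at $k=n^{0.3}$ the one-pass memory complexity is $n^{1.4\pm o(1)}$, where the earlier lower bound was $n^{0.8}$. The second bound shows that the memory requirement jumps at $k=\sqrt n$. Polynomially below this size it exceeds $\sqrt n$ bits, and above it a single edge counter suffices.

#### 1.1.2 Related Problems

**Informal Result 2.** *Let $k,\alpha\le n^{1/3-\Omega(1)}$.*

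1. *Detecting a planted $k\times k$ biclique from a stream of rows requires $ps\ge n^{2-o(1)}/k^2$.*
2. *Detecting a planted $k$-clique requires $n^{2-o(1)}/k^2$ adaptive linear queries with polynomially bounded integer entries.*
3. *Approximating the clique number or the independence number within a factor $\alpha$ in a vertex-arrival stream requires $ps\ge n^{2-o(1)}/\alpha^2$.*

All three exponents are optimal. In this range, the first two items answer the questions of [GHPS26] and [RWYZ21]. For the third problem, the previous lower bound was of order $n^2/\alpha^5$ and applied to one pass [CDK19, Sun24].

### 1.2 Proof Techniques

Our starting point is the method of Dudeja and Hsu [DH24] for Tensor PCA. They regard memory states as a communication transcript, and they study the likelihood ratio conditioned on that transcript as a function of the entire hidden parameter. They truncate it to low degree, linearize its norm over the prior, and bound the result by a high moment of a polynomial. The order of the moment is the number of bits being conditioned on.

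That method adds up the information sent by many machines. For Planted Clique this loses a polynomial factor, because a blackboard keeps everything that the streaming algorithm has forgotten. We make two changes.

First, we split the stream recursively and never condition on more than $O(\log n)$ of its positions at once. Each piece of the stream receives a surrogate for its conditional likelihood ratio. We show that if the surrogates multiply correctly up to a small error, then these errors only add up over the recursion.

Second, a plain low-degree truncation is not an adequate surrogate. The memory can hold the whole neighborhood of a clique vertex, and then the expansion diverges. We therefore identify a small set of *heavy* vertices, keep their edges exactly, and truncate only the remaining edges. The moment method then bounds the error by an arbitrarily small power of $n$.

### 1.3 Related Work

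#### 1.3.1 Hardness of Planted Clique

Spectral methods succeed when $k\gtrsim\sqrt n$ [AKS98]. Below this size, lower bounds are known for statistical queries [FGRVX17] and for sum-of-squares relaxations [BHKKMP19]. Our grouping of monomials by graph shape follows the latter work. Rácz and Schiffer [RS20] showed that the edge-query complexity is $\tilde\Theta(n^2/k^2)$, and the sampling algorithm above is theirs. Chen and Grossman [CG19] proved broadcast lower bounds for directed graphs with $k\le n^{1/4-\Omega(1)}$.

#### 1.3.2 Memory and Communication Lower Bounds

The closest results are [RWYZ21] and [GHPS26], both based on information complexity. For worst-case edge streams, the one-pass memory needed to $\alpha$-approximate the clique number is $\tilde\Theta(n^2/\alpha^2)$ [HSSW12].

Our heavy sets are a vertex version of the density-restoring decompositions of [GLMWZ16, GPW20]. Related decompositions were used for multi-pass Max-Cut lower bounds in [FMW25]. The idea of repeatedly truncating a small-space computation to low degree comes from pseudorandomness for branching programs [CHRT18, FK18]. The Gaussian moment estimate in Appendix B.4.3 is of the kind studied by Latała [Lat06].

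## 2 Graph Streams and Computational Constraints

### 2.1 Notation

**Graphs.** Let $\mathcal E$ be the set of pairs from $[n]$. A graph is a vector $x\in\{\pm1\}^{\mathcal E}$, where $+1$ marks an edge. We write $x_I$ for its restriction to $I\subseteq\mathcal E$, and $\chi_F(x)=\prod_{e\in F}x_e$. For a vertex set $S$, $I[S]$ denotes the pairs of $I$ inside $S$, and $\partial S$ denotes the pairs that meet $S$.

**Distributions.** $\mathbb P_0$ and $\mathbb E_0$ refer to uniform $x$. The law $\mathbb P_S$ is $\mathbb P_0$ conditioned on $S$ being a clique. The likelihood ratio of $x_I$ is
$$L_I(S,x)=\prod_{e\in I[S]}(1+x_e)=\sum_{F\subseteq I[S]}\chi_F(x).$$
Put $\rho=k/n$. Under the prior $\pi$, each vertex belongs to $S$ independently with probability $\rho$. We write $\sigma_u=\mathbf 1(u\in S)$. An unmarked $\mathbb E$ averages over independent $S\sim\pi$ and $x\sim\mathbb P_0$.

**Miscellaneous.** For scalars $z_u$ we write $z_U=\prod_{u\in U}z_u$. The norm $\|\cdot\|$ is Euclidean. A quantity is *negligible* if it is $O(n^{-c})$ for every $c$. The letter $C$ denotes constants that depend only on the parameter $\varepsilon$ of Theorem 1, and $n$ is assumed large in terms of $\varepsilon$.

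### 2.2 Memory Bounded Algorithms

A *stream order* is an ordered partition $E_1,\dots,E_N$ of $\mathcal E$ into nonempty sets, where the pairs in each $E_i$ share a vertex. Single pairs give edge streams. The sets $\{uv:u<v\}$, for $v=2,\dots,n$, give vertex-arrival streams.

**Definition 1** (Algorithm with resource profile $(p,s)$). The algorithm has a state in $\{0,1\}^s$, initially zero, and makes $p$ passes. Let $Y_t$ be its state after pass $t$. At step $i$ of pass $t$ it performs an arbitrary update
$$\mathtt{state}\leftarrow f_{t,i}(\mathtt{state},\,x_{E_i},\,Y_1,\dots,Y_{t-1}).$$
Its output is a function of $Y=(Y_1,\dots,Y_p)$.

Free access to the earlier $Y_t$ only strengthens the model. The definition also covers algorithms that see only the edges that are present.

Let $\Pi_i\in\{0,1\}^{ps}$ list the states after step $i$ in all passes. Thus $\Pi_N=Y$, and the list $\Pi_0$ of starting states is a function of $Y$. We use the rectangle property behind the simulation of [AMS99].

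**Fact 1.** *Let $0=i_0<i_1<\dots<i_m=N$. Any nonempty event that fixes $\Pi_{i_0},\dots,\Pi_{i_m}$ is a product set over the $m$ segments of the stream. The factor for a segment depends only on $Y$ and on the two lists at its ends.*

*Proof.* The factor consists of the inputs to the segment that, in every pass, carry the prescribed incoming state to the prescribed outgoing state. These conditions are necessary, and they are sufficient by induction along the execution. ∎

**Remark 1** (Randomness). We treat deterministic algorithms and fixed orders. Our bounds are uniform in both. They extend to random coins and random orders, independent of $(S,x)$, by conditioning.

## 3 Lower Bounds for Memory Bounded Algorithms

### 3.1 Surrogate Likelihood Ratios

For a nonempty $A\subseteq\{\pm1\}^I$, let $Z_A(S)$ be the average of $L_I(S,x)$ over $x\in A$. When $A$ is the event $\{Y=y\}$, we have $Z_A(S)=\mathbb P_S(Y=y)/\mathbb P_0(Y=y)$.

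Build a balanced binary tree whose leaves are $E_1,\dots,E_N$. A node $v$ corresponds to a segment $I_v\subseteq\mathcal E$. Let $\mathcal F_v$ be the partition of inputs according to $Y$ and the lists $\Pi_i$ at the split points of the proper ancestors of $v$. It has at most $2^{ps(1+\lceil\log_2N\rceil)}$ atoms.

By Fact 1, the atom of $\mathcal F_v$ containing $x$ has the form $A\times B$, with $A$ over $I_v$ and $B$ over its complement. The two children $v_1,v_2$ have the same partition. Its atom has the form $A_1\times A_2\times B$, with the same $B$.

**Proposition 1.** *Suppose a real function $\widehat Z_A(S)$ is given for every $I$ and every nonempty $A\subseteq\{\pm1\}^I$, with $\widehat Z_A=1$ when $I=\emptyset$. For a leaf $v$, put*
$$\mathrm{err}_v=\mathbb E\big|\widehat Z_A\widehat Z_B-Z_A\widehat Z_B\big|.$$
*For an internal node, put $\Theta=\widehat Z_{A_1}\widehat Z_{A_2}\widehat Z_B$ and*
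$$\mathrm{err}_v=\mathbb E\big|\mathbb E_0[\Theta\mid\mathcal F_v]-\widehat Z_A\widehat Z_B\big|+\mathbb E\big|\Theta-\widehat Z_{A_1}\widehat Z_{A_2\times B}\big|+\mathbb E\big|\Theta-\widehat Z_{A_2}\widehat Z_{A_1\times B}\big|.$$
*Then, at the root, $\mathbb E(\widehat Z_A-Z_A)^+\le\sum_v\mathrm{err}_v$.*

The proof appears in Appendix A. The surrogates may be negative, and the true likelihood ratio enters the errors only at the leaves.

### 3.2 Linearization and Geometric Inequalities

We estimate the errors with the moment form of the geometric inequality [HÖW18, DH24], combined with hypercontractivity.

**Fact 2** ([O'D14, Theorem 9.21]). *A polynomial $f$ of degree at most $j$ in independent uniform signs satisfies $\|f\|_m\le m^{j/2}\|f\|_2$ for all $m\ge2$.*

**Lemma 1.** *Let $m\ge2$, and let $\mu,\nu$ be probability measures with $\mu\le2^{cm}\nu$.*

1. *For every $f$, $\|f\|_{L^m(\mu)}\le2^c\|f\|_{L^m(\nu)}$.*
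2. *Let $z_1,z_2,\dots$ be independent and centered under $\nu$, with $|z_i|\le\beta$. For any Euclidean vectors $a_U$,*
$$\Big\|\sum_{|U|=j}a_Uz_U\Big\|_{L^m(\mu)}\le2^c(\beta^2m)^{j/2}\Big(\sum_U\|a_U\|^2\Big)^{1/2}.$$
3. *For the same variables, $\sum_{|U|=j}(\mathbb E_\mu z_U)^2\le4^c(\beta^2m)^j$.*

The proof appears in Appendix A.

### 3.3 Comparison to Prior Works

The usual reduction gives the stream to $m$ players, who write $mps$ bits on a blackboard. For any division of the edges, the players can run the sampling algorithm with $\tilde O(n^2/k^2)$ bits in total. A lower bound on total communication can therefore yield no more than $ps\gtrsim n^2/(mk^2)$, up to logarithms. The argument of [RWYZ21] uses $m=\binom k2$. In Proposition 1, each error involves only $O(ps\log n)$ bits, and the number of segments affects only how many errors are summed.

## 4 Planted Clique

### 4.1 Problem Formulation

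The task is to distinguish $x\sim\mathbb P_0$ from $x\sim\mathbb P_S$, where $S$ is drawn from a prior $\pi_*$. We allow three priors:

1. the binomial prior $\pi$;
2. the uniform law on $k$-subsets of $[n]$;
3. for even $n$ and $k$, the uniform law on sets with $k/2$ vertices in each of two fixed halves of $[n]$.

Let $g=\mathrm d\pi_*/\mathrm d\pi$. These priors impose $t=0,1,2$ size constraints, respectively. By Stirling's formula, $g\le Ck^{t/2}$.

### 4.2 Statistical-Computational Gap in Planted Clique

**Impossible phase.** For $k\le(2-\Omega(1))\log_2n$, no test reliably detects a planted $k$-clique.

**Conjectured hard phase.** For $(2+\Omega(1))\log_2n\le k\le n^{1/2-\Omega(1)}$, exhaustive search succeeds, and no polynomial-time test is known.

**Easy phase.** For $k=\omega(\sqrt n)$, counting edges succeeds with one pass and $O(\log n)$ bits.

### 4.3 Computational Lower Bound

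Write $\mathbb P_S^Y$ and $\mathbb P_0^Y$ for the laws of $Y$.

**Theorem 1.** *Fix $\varepsilon\in(0,1/3)$, a stream order, and one of the three priors. Consider an algorithm with resource profile $(p,s)$ in either of the regimes*
$$\text{(I)}\quad k\le n^{1/3-\varepsilon},\ \ ps\le\frac{n^{2-\varepsilon}}{k^2};\qquad\qquad\text{(II)}\quad k\le n^{1/2-\varepsilon},\ \ ps\le\frac{n^{2-\varepsilon}}{k^3}.$$
*Then*
$$\mathbb E_{S\sim\pi_*}\,d_{\mathsf{TV}}\big(\mathbb P_S^Y,\mathbb P_0^Y\big)\le Cn^{-\varepsilon/20}.\tag{1}$$

In particular, the advantage of any test based on $Y$ is at most $Cn^{-\varepsilon/20}$. The probability of outputting even one clique vertex is at most $k/n+Cn^{-\varepsilon/20}$.

### 4.4 Discussion of Theorem 1

#### 4.4.1 Tightness

Let $k\ge10\log_2n$, and store the graph on $\lceil10(n/k)\log_2n\rceil$ fixed vertices [RS20]. With probability $1-o(1)$, this subgraph has a clique of size at least $3\log_2n$ under the planted law and has none under $\mathbb P_0$. This takes one pass and $O((n/k)^2\log^2n)$ bits. Since $\varepsilon$ can be taken arbitrarily small, regime (I) determines the optimal value of $ps$ up to a factor $n^{o(1)}$.

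#### 4.4.2 Consequences for Related Problems

**Corollary 1.** *The three statements of Informal Result 2 hold.*

*Proof.* For bicliques, use the third prior with parameters $(2n,2k)$. The pairs between the halves form a planted biclique instance, and each row is a set of pairs with a common vertex. Place the other pairs at the end of the stream and ignore them.

An algorithm making $p$ adaptive linear queries can evaluate one query per pass with $s=O(\log n)$. Definition 1 supplies the earlier answers. This includes vector-matrix-vector queries.

An $\alpha$-approximation to the clique number detects a planted clique of size $\lceil4\alpha\log_2n\rceil$, since $G(n,1/2)$ has clique number below $3\log_2n$ with high probability. Complementing the graph gives the claim for the independence number. ∎

Sampling matches the first two bounds, and the algorithm of [HSSW12] matches the third.

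#### 4.4.3 Cliques Larger than $n^{1/3}$

We do not determine the memory needed for detection when $n^{1/3}\le k\le n^{1/2}$. However, the stronger conclusion (1) cannot be improved there.

To see this, let $n^{1/3+\varepsilon}\le k\le\sqrt n$. Take disjoint vertex sets $X,X'$ of sizes $\lceil n^2\log n/k^3\rceil$ and $\lfloor n/2\rfloor$. Store $d_u=\sum_{w\in X'}x_{uw}$ for each $u\in X$, using $\tilde O(n^2/k^3)$ bits. The statistic $\sum_{u\in S\cap X}d_u$ has mean $0$ under $\mathbb P_0$ and mean $|S\cap X||S\cap X'|$ under $\mathbb P_S$. Its variance is at most $n|S\cap X|$ under both laws. For typical $S$, the means differ by $\Omega(\sqrt{\log n})$ standard deviations, so the left side of (1) tends to $1$.

A bound of $n^2/k^2$ in this range would therefore need an argument that allows the output to carry information about $S$.

### 4.5 Proof of Theorem 1

**Parameters.** Let $q$ be the largest even integer not exceeding $n^{2-\varepsilon/2}/k^2$ in regime (I), or $n^{2-\varepsilon/2}/k^3$ in regime (II). Every $\mathcal F_v$ has at most $2^q$ atoms. Set
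$$\gamma=n^{-\varepsilon/5},\quad b=\lceil\sqrt q\log n\rceil,\quad h=10q/b,\quad J=\lceil(120/\varepsilon)^2\rceil,\quad K=\lceil30(J+1)/\varepsilon\rceil.$$
For large $n$,
$$n^{1/4}\le b\le q,\qquad(n+1)^{6h}\le2^b,\qquad\max\{\rho b,\ \rho^2q,\ \rho n^{(1+\varepsilon)/2}\}\le\gamma.\tag{2}$$
In addition, $\rho k^2\le\gamma$ in regime (I), and $\rho^3nq\le\gamma$ in regime (II). The choices of $J$ and $K$ give
$$\gamma^{\sqrt J/4}\le n^{-6},\qquad n^{6J}\gamma^K\le n^{-6}.\tag{3}$$

**Heavy vertices.** For $x\in A\subseteq\{\pm1\}^I$ and $T\subseteq[n]$, define
$$\mathrm{den}_A(T,x)=2^{|I\cap\partial T|}\Pr_{x'\in A}\big(x'_{I\cap\partial T}=x_{I\cap\partial T}\big),$$
where $x'$ is uniform on $A$. The *heavy set* $H_A(x)$ is a maximizer of $2^{-b|T|}\mathrm{den}_A(T,x)$, with ties broken by a fixed rule. Comparison with $T=\emptyset$ shows
$$2^{b|H_A(x)|}\le\mathrm{den}_A(H_A(x),x)\le2^{|I|}/|A|.\tag{4}$$

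**Surrogates.** For a vertex set $H$, let
$$\ell_{I,H}(S,x)=\mathbf 1(|S\cap H|\le K)\sum_{F\subseteq I[S]:\ |F\setminus\partial H|\le J}\chi_F(x).$$
Let $\widehat Z_A(S)$ be the average of $\ell_{I,H_A(x)}(S,x)$ over $x\in A$.

A *factorization* $(\mathcal F,\mathcal P)$ consists of a partition $\mathcal P=(I_1,I_2,I_3)$ of $\mathcal E$, with empty parts allowed, and a partition $\mathcal F$ of the inputs into at most $2^q$ product sets $A_1\times A_2\times A_3$. Its heavy sets are $\mathbf H(x)=(H_{A_a}(x_{I_a}))_{a\le3}$. For any triple $\mathbf H$ of vertex sets, put
$$\ell_{\mathcal P,\mathbf H}=\prod_a\ell_{I_a,H_a},\qquad\Phi(\mathcal P,\mathbf H)=\bigcup_a(I_a\cap\partial H_a).$$
Because the atoms are products,
$$\widehat Z_{A_1}\widehat Z_{A_2}\widehat Z_{A_3}=\mathbb E_0[\ell_{\mathcal P,\mathbf H(x)}\mid\mathcal F].\tag{5}$$

The main estimate says that (5) barely changes if we treat more edges exactly or regroup the truncation.

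**Proposition 2** (Stability). *Let $(\mathcal F,\mathcal P)$ be a factorization with heavy sets $\mathbf H(x)$. Let $\mathcal P'$ be any partition of $\mathcal E$ into three parts. Let $\mathbf H'(x)$ be any triple of vertex sets, depending on $x$, such that $\Phi(\mathcal P',\mathbf H'(x))\supseteq\Phi(\mathcal P,\mathbf H(x))$ for all $x$ and $\mathbb P_0(\max_a|H'_a|>h)\le2^{-q}$. Then*
$$\mathbb E\big|\mathbb E_0[\ell_{\mathcal P,\mathbf H(x)}-\ell_{\mathcal P',\mathbf H'(x)}\mid\mathcal F]\big|\le Cn^{-6}.$$

**Proposition 3** (Bound at the root). *If $A$ is the atom of the root partition, then $\mathbb E[g\,|\widehat Z_A-1|]\le C\gamma^{1/4}$.*

Both propositions are proved in Appendix B.

*Proof of Theorem 1.* We bound the errors in Proposition 1.

At an internal node, each of the three terms compares two expressions of the form (5). Let $H^*(x)$ be the union of the at most five heavy sets that occur in them. Outside an event of probability $2^{-q}$, the atom of $\mathcal F_{v_1}$ has probability at least $2^{-2q}$, and then (4) gives $|H^*|\le h$. Apply Proposition 2 to each of the two expressions, with $\mathcal P'=(\mathcal E,\emptyset,\emptyset)$ and $\mathbf H'=(H^*,\emptyset,\emptyset)$. Both are within $Cn^{-6}$ in $L^1$ of the conditional expectation of $\ell_{\mathcal E,H^*}$. For the first term we also use that conditioning further on the coarser partition $\mathcal F_v$ is an $L^1$ contraction. Hence $\mathrm{err}_v\le Cn^{-6}$.

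At a leaf, the pairs in $I_v$ share a vertex $w$, so $L_{I_v}=\ell_{I_v,\{w\}}$. Apply Proposition 2 with the same partition and with $H_A$ replaced by $\{w\}$. Again $\mathrm{err}_v\le Cn^{-6}$.

The tree has at most $n^2$ nodes, so $\mathbb E(\widehat Z_A-Z_A)^+\le Cn^{-4}$ at the root. Since $g\le Ck$,
$$\mathbb E_{\pi_*}d_{\mathsf{TV}}(\mathbb P^Y_S,\mathbb P^Y_0)=\mathbb E[g(1-Z_A)^+]\le\mathbb E[g|1-\widehat Z_A|]+Ckn^{-4}\le C\gamma^{1/4}.\qquad∎$$

## Appendix A: Proofs of the Surrogate Bound and Geometric Inequalities

*Proof of Proposition 1.* Let $\widetilde Z_A$ be the point of the interval $[0,Z_A]$ closest to $\widehat Z_A$, and let $d_A=|\widehat Z_A-\widetilde Z_A|$. The interval contains $0$, so both $\widetilde Z_A$ and $d_A$ are at most $|\widehat Z_A|$. Define
$$\Delta_v=\mathbb E\big[d_A\,|\widehat Z_B|\big].$$
At a leaf, $\Delta_v\le\mathrm{err}_v$. At the root, $\Delta_v\ge\mathbb E(\widehat Z_A-Z_A)^+$.

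At an internal node, $Z_A=\mathbb E_0[Z_{A_1}Z_{A_2}\mid\mathcal F_v]$. Hence $\mathbb E_0[\widetilde Z_{A_1}\widetilde Z_{A_2}\mid\mathcal F_v]$ lies in $[0,Z_A]$, and so
$$d_A\le\big|\widehat Z_A-\mathbb E_0[\widehat Z_{A_1}\widehat Z_{A_2}\mid\mathcal F_v]\big|+\mathbb E_0\big[d_{A_1}|\widehat Z_{A_2}|+d_{A_2}|\widehat Z_{A_1}|\ \big|\ \mathcal F_v\big].$$
Multiply by $|\widehat Z_B|$ and take expectations. Since $d_{A_1}\le|\widehat Z_{A_1}|$,
$$d_{A_1}|\widehat Z_{A_2}\widehat Z_B|\le d_{A_1}|\widehat Z_{A_2\times B}|+|\Theta-\widehat Z_{A_1}\widehat Z_{A_2\times B}|.$$
The same holds with the children exchanged. Thus $\Delta_v\le\Delta_{v_1}+\Delta_{v_2}+\mathrm{err}_v$, and we sum over the tree. ∎

*Proof of Lemma 1.* Item 1 is immediate. For item 2, under $\nu$ write $z_i=\beta\,\mathbb E[\zeta_i\mid z_i]$, where the pairs $(z_i,\zeta_i)$ are independent and each $\zeta_i$ is a uniform sign. By multilinearity and Jensen's inequality, replacing $z_i$ by $\beta\zeta_i$ can only increase the norm. Apply Fact 2 to each coordinate, combine the squares of the coordinates by Minkowski's inequality in $L^{m/2}$, and use item 1. Item 3 follows by taking $a_U=\mathbb E_\mu z_U$. ∎

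## Appendix B: Proofs for Planted Clique

### B.1 Setup

Fix the data of Proposition 2. Write $\ell,\Phi$ for the objects built from $(\mathcal P,\mathbf H(x))$, and $\ell',\Phi'$ for those built from $(\mathcal P',\mathbf H'(x))$. Let $H$ be the union of all six sets $H_a,H'_a$, and put $R=4K+6J$. The *color* of a pair $e\in I_a\cap I'_{a'}$ is $(a,a')$. Colors do not depend on $x$.

**Vertex classes.** For $1\le r\le R$, a uniformly random tuple $(V_1,\dots,V_r)$ of disjoint vertex sets of size $\lfloor n/(2^{K+5}R)\rfloor$ satisfies
$$\Pr(\phi(a)\in V_a\text{ for all }a)=\beta_r\ge1/C\quad\text{for every injective }\phi:[r]\to[n].\tag{6}$$
These are at most $n^r$ linear conditions. By Carathéodory's theorem, they also hold for a law supported on at most $n^r+1$ such tuples. Fix these laws. Let $\mathscr V$ consist of all classes in their supports, together with $[n]$ and its two halves.

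**Lemma 2** (Typical graphs). *All but a negligible fraction of graphs $x$ have the following property, and are called typical. Let $|T|,r\le2R$, let $V_1,\dots,V_r\in\mathscr V$, and let $X\subseteq[n]$ have size at most $b$. Let $G$ be a graph on $T\sqcup[r]$ in which $i$ vertices of $[r]$ are isolated. Prescribe a color for every pair from $T\sqcup[r]$. Then*
$$\rho^r\Big|\sum_\phi\chi_{\phi(G)}(x)\Big|\le C\gamma^{r-i}k^i,$$
*where $\phi$ ranges over injective maps that fix $T\subseteq[n]$, send each $a\in[r]$ into $V_a\setminus X$, and respect the prescribed colors.*

**Cells.** Refine $\mathcal F$ according to $\mathbf H(x)$, $\mathbf H'(x)$, the values $x_\Phi$, and whether $x$ is typical. Call the resulting parts *cells*.

**Lemma 3** (Good cells). *There is a family of good cells with the following properties.*

1. *On a good cell, every $x$ is typical and $|H|\le b$.*
2. *Under the uniform measure $\mu$ on a good cell, $x_{\mathcal E\setminus\Phi}$ has density at most $2^{4q}$. For every vertex set $T$, $x_{\partial T\setminus\Phi}$ has density at most $2^{b(3|T|+2)}$. Densities are relative to uniform signs.*
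3. *If $\mathcal N$ is the union of the other cells, then $\mathbb E[\mathbf 1_{\mathcal N}(1+|\ell|+|\ell'|)]$ is negligible.*

The proofs of all lemmas in this appendix are in Appendix B.4.

### B.2 The Likelihood Ratio on a Good Cell

Fix a good cell, and let $\overline H=[n]\setminus H$. We condition on $W=S\cap H$. Assume that $|W\cap H_a|\le K$ for each $a$, since otherwise $\ell=0$. For $u\in\overline H$, put
$$\theta_u=\prod_{w\in W:\ wu\in\Phi}(1+x_{wu}).$$
This is constant on the cell and involves at most $3K$ vertices $w$. Once the colors of the pairs $wu$ are fixed, $\theta_u-1$ is a sum of nonconstant characters. Lemma 2 therefore gives, when $\Sigma$ is $[n]$ or one of its halves,
$$\rho\,\Big|\sum_{u\in\Sigma\setminus H}(\theta_u-1)\Big|\le C\gamma.\tag{7}$$
It follows that
$$\lambda_W:=\mathbb E_\pi[\mathbf 1(S\cap H=W)L_\Phi]\le(2^{3K}\rho)^{|W|}\prod_{u\in\overline H}(1-\rho+\rho\theta_u)\le2(2^{3K}\rho)^{|W|}.$$
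Since $\rho|H|\le\gamma$, summing over the sets $W$ under consideration gives
$$\sum_{|W|=j}\lambda_W\le2(2^{3K}\gamma)^j.\tag{8}$$

Now suppose $|W|\le K$. The measure $\mathbf 1(S\cap H=W)L_\Phi\,\pi$ equals $\lambda_W\pi_W$. Under $\pi_W$, we have $S\cap H=W$, and the variables $\sigma_u$ for $u\in\overline H$ are independent with means
$$\rho_u=\frac{\rho\theta_u}{1-\rho+\rho\theta_u}\le2^{K+1}\rho.$$
For fixed colors, $\rho_u/\rho$ and its square are linear combinations, with bounded coefficients, of characters on the pairs $wu\in\Phi$ with $w\in W$. This lets us use them as weights in Lemma 2.

For a pair inside $W\cup\overline H$, membership in $\Phi$ or $\Phi'$ is determined by its color and its endpoints in $W$. An *$r$-shape* is an edge-colored simple graph $G$ on $W\sqcup[r]$ such that no vertex of $[r]$ is isolated and no edge is of a type belonging to $\Phi$. Define
$$\Lambda_G(S)=\sum_\phi\ \prod_{a\in[r]}\sigma_{\phi(a)}\ \mathbb E_\mu\prod_{e\in G}\Big(x_{\phi(e)}\,\mathbf 1\big(\phi(e)\text{ has the color of }e\big)\Big),$$
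where $\phi$ fixes $W$ and maps $[r]$ injectively into $\overline H$.

**Lemma 4** (Shapes of bounded size). *For $r\le R$, every $r$-shape $G$, and the density $g$ of each of the three priors,*
$$\mathbb E_{\pi_W}\big[g\,|\Lambda_G|\big]\le C\gamma^{r/4}.$$

**Lemma 5** (Large stars). *For $u\in\overline H$, let $z_u=\prod_{w\in W:\,wu\in\Phi'\setminus\Phi}(1+x_{wu})-1$. Let $U_0\subseteq\overline H$ have size at most $6J$, and let $|\psi(x)|\le1$. For every $j$,*
$$\mathbb E_{\pi_W}\Big|\sum_{U\subseteq\overline H\setminus U_0,\ |U|=j}\sigma_U\,\mathbb E_\mu[\psi z_U]\Big|\le C\gamma^{j/4},$$
*where $C$ does not depend on $j$.*

### B.3 Proofs of Propositions 2 and 3

*Proof of Proposition 2.* By Jensen's inequality and Lemma 3, it suffices to show that $\mathbb E_\pi|\mathbb E_\mu(\ell-\ell')|\le Cn^{-6}$ on each good cell.

**Step 1: Many heavy vertices in the clique.** We have $|\ell|\le n^{6J}L_\Phi$. By (8), the event $|W|>K$ contributes at most $Cn^{6J}\gamma^K\le Cn^{-6}$ to $\mathbb E_\pi|\mathbb E_\mu\ell|$. The same argument, with $\Phi'$ in place of $\Phi$, applies to $\ell'$ for each typical $x$.

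For $|W|\le K$, all cardinality indicators equal $1$. Since $\Phi\subseteq\Phi'$,
$$\ell-\ell'=L_\Phi\sum_{F\subseteq\mathcal E[S]\setminus\Phi}\big(c(F)-c'(F)\big)\chi_F.$$
Here $c(F)$ indicates that $|F\cap I_a|\le J$ for all $a$, and $c'(F)$ indicates that $|(F\cap I'_a)\setminus\Phi'|\le J$ for all $a$. Let $r(F)$ be the number of vertices of $\overline H$ touched by $F$.

**Step 2: Terms with $r(F)\le R$.** The coefficients depend only on the shape of $F$. After applying $\mathbb E_\mu$, the terms of the sum with $r(F)=r$ add up to
$$\frac1{r!}\sum_G\big(c(G)-c'(G)\big)\Lambda_G,$$
where $G$ ranges over the boundedly many $r$-shapes. A nonzero coefficient requires more than $J$ edges, and hence $|W|+r>\sqrt J$. By (8), Lemma 4 with $g=1$, and (3), these terms contribute at most
$$C\sum_{j\le K,\ r\le R,\ j+r>\sqrt J}\gamma^{j+r/4}\le Cn^{-6}.$$

**Step 3: Terms with $r(F)>R$.** Here $c(F)=0$. If $c'(F)=1$, then $F_0=F\setminus\Phi'$ has at most $3J$ edges. There are at most $n^{6J}$ choices of $F_0$, and $c'(F)$ depends only on $F_0$.

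Fix $F_0$, and let $U_0$ be its vertex set in $\overline H$. Every other edge of $F$ meets $W$. The sum of $\chi_F$ over those $F$ whose vertex set in $\overline H\setminus U_0$ equals $U$ is $\psi z_U$, where
$$\psi=\chi_{F_0}\prod_{e\in(\Phi'\setminus\Phi)[W\cup U_0]}(1+x_e),\qquad|\psi|\le C.$$
The condition $r(F)>R$ reads $|U|>R-|U_0|$, and $R-|U_0|\ge4K$. By Lemma 5 and (8), the total contribution is at most $Cn^{6J}\gamma^K\le Cn^{-6}$. ∎

*Proof of Proposition 3.* Take $\mathcal P=\mathcal P'=(\mathcal E,\emptyset,\emptyset)$ and $\mathbf H'=\mathbf H$. Since $g\le Ck$, it again suffices to treat a good cell.

On $W=\emptyset$ we have $L_\Phi=1$, and $\mathbb E_\mu\ell-1$ is a bounded linear combination of the $\Lambda_G$ with $1\le r\le2J$. By Lemma 4, it contributes at most $C\gamma^{1/4}$.

On $W\ne\emptyset$, we bound $|\mathbb E_\mu\ell-1|$ by $1+|\mathbb E_\mu\ell|$. The first term contributes $\pi_*(S\cap H\ne\emptyset)\le\rho|H|\le\gamma$. The second vanishes when $|W|>K$, and otherwise contributes at most $C\gamma$ by (8) and Lemma 4. ∎

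### B.4 Omitted Proofs from Appendices B.1 and B.2

#### B.4.1 Proof of Lemma 2

First suppose $X=\emptyset$, $i=0$ and $r\ge1$, and allow $|T|\le4R$. The character $\chi_{\phi(G)}$ determines the image of $\phi$, so it occurs at most $r!$ times. The sum is therefore a polynomial of bounded degree whose squared $L^2$ norm is at most $r!\,n^r$.

By Fact 2 and Markov's inequality, its absolute value exceeds $n^{\varepsilon/2}\sqrt{r!\,n^r}$ with negligible probability. There are only $n^{O(1)}$ such polynomials. When none exceeds its threshold, (2) gives the bound $C\gamma^r$ for all of them. The case $r=0$ is trivial.

For the general case, write $\mathbf 1_{V_a\setminus X}=\mathbf 1_{V_a}-\mathbf 1_{V_a\cap X}$ for each non-isolated $a$, and expand. Fix the images of the isolated vertices and of the vertices sent into $X$, and add them to $T$. Including its factor $\rho$, each isolated vertex costs at most $\rho n=k$, and each vertex sent into $X$ costs at most $\rho b\le\gamma$. The first case bounds the remaining sum. ∎

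#### B.4.2 Proof of Lemma 3

Discard the atypical graphs, the atoms of $\mathcal F$ with probability below $2^{-2q}$, and the graphs with some $|H'_a|>h$. Their total probability is negligible. By (4), all six sets now have size at most $h$. By (2), $|H|\le6h\le b$, and the label $(\mathbf H,\mathbf H')$ takes at most $2^b$ values.

For a remaining cell $\mathcal C$, let $\mathcal B\supseteq\mathcal C$ be the set of inputs in the same atom with the same values on the set $\Phi$ of that cell. For a fixed label, the sets $\mathcal B$ are disjoint. So the cells with $|\mathcal C|<2^{-2b}|\mathcal B|$ have total probability at most $2^{-b}$. Discard these too, and call the rest good.

Let $x$ belong to a good cell. Under the uniform measure on $\mathcal B$, the density of the coordinates in $\partial T\setminus\Phi$, evaluated at $x$, is
$$\prod_{a=1}^3\frac{\mathrm{den}_{A_a}(H_a\cup T,x_{I_a})}{\mathrm{den}_{A_a}(H_a,x_{I_a})}.$$
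By the maximality of $H_a$, this is at most $2^{3b|T|}$. For $T=[n]$ it is also at most $2^{2q}$, because the denominators are at least $1$. Passing from $\mathcal B$ to $\mathcal C$ costs a factor $2^{2b}\le2^{2q}$. This proves item 2.

For item 3, every $x$ satisfies
$$\mathbb E_\pi|\ell|\le n^{6J}\sum_{\mathbf W}\mathbb E_\pi\big[\mathbf 1(W_1\cup W_2\cup W_3\subseteq S)\,L_{\Phi(\mathcal P,\mathbf W)}\big],$$
where $\mathbf W$ ranges over the $n^{O(1)}$ triples with $|W_a|\le K$. Each summand is at most $C\exp(\rho\sum_u(\theta_u-1))$. Here $u$ ranges over the vertices outside $\bigcup_aW_a$, and $\theta_u$ is defined from $\Phi(\mathcal P,\mathbf W)$.

Under $\mathbb P_0$, the variables $\theta_u-1$ are independent, centered and bounded. By Hoeffding's lemma, each summand has second moment at most $Ce^{C\rho^2n}\le C$. Cauchy–Schwarz gives $\mathbb E[\mathbf 1_{\mathcal N}|\ell|]\le n^{O(1)}\sqrt{\mathbb P_0(\mathcal N)}$, which is negligible. The same argument applies to $\ell'$. ∎

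#### B.4.3 Proof of Lemma 4

**Step 1: Reduction to a second moment.** By (6), $\Lambda_G$ is $\beta_r^{-1}$ times an average of sums $f$ in which $\phi(a)$ ranges over $V_a\setminus H$, for disjoint classes $V_a$. Each such $f$ depends only on the $\sigma_u$ with $u\in\bigcup_aV_a$. The means of these variables sum to at most $k/16$.

Consider a set $\Sigma$ on which $\pi_*$ fixes $|S\cap\Sigma|$. By (7), the means $\rho_u$ on $\Sigma\setminus H$ sum to at least $k/3$. After conditioning on the variables in the classes, $|S\cap\Sigma|$ therefore has variance at least $k/5$. A sum of independent Bernoulli variables with variance $v$ has atoms of size $O(v^{-1/2})$, because its characteristic function has modulus at most $e^{-v(1-\cos\vartheta)}$. Hence the $t$ size constraints hold with conditional probability at most $Ck^{-t/2}$, and the conditional mean of $g$ is at most $C$.

This settles $r=0$, where $|\Lambda_G|\le1$. For $r\ge1$, it remains to prove $\|f\|_{L^2(\pi_W)}\le C\gamma^{r/4}$.

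Write $\sigma_u=\rho_u+(\sigma_u-\rho_u)$ and expand $f=\sum_{M\subseteq[r]}f_M$. The *marked* vertices $M$ receive the centered factor, and the *unmarked* vertices receive the factor $\rho_u$. Fix $M$. The centered monomials for different images of $M$ are orthogonal. So $\|f_M\|_2$ is at most $C\rho^{|M|/2}$ times the Euclidean norm of its coefficient vector.

**Step 2: Splitting the shape.** We call the following subgraphs of $G$ on $[r]$ *links*:

- in both regimes, an edge between two marked vertices;
- in regime (I), a two-edge path with marked ends and an unmarked middle;
- in regime (II), an edge between a marked and an unmarked vertex.

Choose a maximal family of vertex-disjoint links. Let $M_1$ and $O$ be their marked and unmarked vertices. Let $U$ be the remaining unmarked vertices. Among the remaining marked vertices, let $M_2$ be those with a neighbor in $U$, and let $D$ be the others.

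By maximality, $M_2\cup D$ is an independent set. So all neighbors of $D$ lie in $W\cup M_1\cup O$. In regime (I), each vertex of $U$ has at most one neighbor in $M_2$. In regime (II), $M_2=\emptyset$. In both regimes, $|M_2|\le|U|$.

Fix images $o$ of $O$ and $\alpha$ of $M_1$, and define three objects.

- The sign $y_{o\alpha}$ is the product of the $x_{\phi(e)}$ over the link edges.
- The vector $z_{o\alpha}$ is indexed by the images of $D$. Its entry is the product of the factors of the edges at $D$, including their color indicators.
- The vector $P_{o\alpha}$ is indexed by the images of $M_2$. Its entry is $\rho^{|M_2|/2}$ times the sum, over images of $U$ weighted by $\prod_{a\in U}\rho_{\phi(a)}$, of the product of all remaining signs and color indicators.

The triangle inequality over $o$ gives
$$\|f_M\|_2\le C\rho^{|M_1|/2+|O|+|D|/2}\sum_o\Big(\sum_\alpha\big\|\mathbb E_\mu[y_{o\alpha}\,P_{o\alpha}\otimes z_{o\alpha}]\big\|^2\Big)^{1/2}.\tag{9}$$

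**Step 3: The vertices in $U\cup M_2$.** We claim that, throughout the cell,
$$\|P_{o\alpha}\|^2\le C\gamma^{|U|}.\tag{10}$$
Factors of edges that miss $U$ can be dropped, since they have modulus at most $1$ and do not depend on the image of $U$. Expand the square as a sum over one image of $M_2$ and two images of $U$. Fix the set $U_=\subseteq U$ on which the two images agree, and let $j=|U_=|$.

Fix all colors, expand the weights in characters, and cancel repeated edges. We obtain boundedly many sums of the form in Lemma 2, each with an extra factor $\rho^j$. The weights involve only pairs in $\Phi$, so they cannot cancel an edge of $G$.

Both copies of each vertex in $U\setminus U_=$ are non-isolated. A vertex of $M_2$ can be isolated only if all its neighbors in $U$ lie in $U_=$, and at most $j$ vertices of $M_2$ have this property. Lemma 2 bounds each sum by
$$C\gamma^{2(|U|-j)}(\rho k)^j\,k^{\min(j,|M_2|)}.$$
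In regime (I), $\rho k^2\le\gamma$. In regime (II), $M_2=\emptyset$ and $\rho k\le\gamma$. This proves (10).

**Step 4: The vertices in $D$.** Call a coordinate a *link coordinate* if it joins $V_a\setminus H$ to $V_{a'}\setminus H$ for a link edge $aa'$. Let $\mathcal G$ be generated by all other coordinates. The classes are disjoint, so $P_{o\alpha}$ and $z_{o\alpha}$ are $\mathcal G$-measurable. In (9) we may therefore replace $y_{o\alpha}$ by $\bar y_{o\alpha}=\mathbb E_\mu[y_{o\alpha}\mid\mathcal G]$.

Let $T$ consist of $W$ and the vertices of $o$ and $\alpha$. For $a\in D$ and $u\in V_a\setminus H$, consider the product of the edge factors at $a$ when $\phi(a)=u$. These variables are functions of $x_{\partial T\setminus\Phi}$. Under uniform signs they are independent, centered, and bounded by $1$. The entries of $z_{o\alpha}$ are distinct monomials of degree $|D|$ in them.

Test $P_{o\alpha}\otimes z_{o\alpha}$ against a unit tensor. Use (10), Hölder's inequality with exponent $b$, and Lemma 1(2) with the density bound of Lemma 3. This gives
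$$\big\|\mathbb E_\mu[\bar y_{o\alpha}P_{o\alpha}\otimes z_{o\alpha}]\big\|\le C\gamma^{|U|/2}b^{|D|/2}\,\|\bar y_{o\alpha}\|_{L^{b/(b-1)}(\mu)}.$$
Since $|\bar y_{o\alpha}|\le1$, the last norm is at most $(\mathbb E_\mu|\bar y_{o\alpha}|)^{1-1/b}\le2\,\mathbb E_\mu|\bar y_{o\alpha}|+2^{1-b}$. Write $\bar y_o=(\bar y_{o\alpha})_\alpha$. By (9), Jensen's inequality and $\rho b\le\gamma$,
$$\|f_M\|_2\le C\gamma^{(|U|+|D|)/2}\rho^{|M_1|/2+|O|}\Big(\mathbb E_\mu\sum_o\|\bar y_o\|+n^R2^{-b}\Big).\tag{11}$$

**Step 5: The links.** Choose $\mathcal G$-measurable unit vectors $\tau_o$ with $\langle\tau_o,\bar y_o\rangle=\|\bar y_o\|$. Then
$$\mathbb E_\mu\sum_o\|\bar y_o\|=\mathbb E_\mu\Psi,\qquad\Psi=\sum_{o,\alpha}\tau_{o\alpha}\,y_{o\alpha}.$$
By Lemma 1(1) and Lemma 3, this is at most $16\|\Psi\|_q$, where the coordinates outside $\Phi$ are now uniform.

Condition on $\mathcal G$. A uniform sign is $\sqrt{\pi/2}$ times the conditional mean of a standard Gaussian given its sign. By Jensen's inequality, we may replace the link coordinates by independent Gaussians at the cost of a constant factor in the norm.

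Wick's formula expresses the $q$-th moment as a sum over one perfect matching of $[q]$ for each link edge, and over indices $o^1,\dots,o^q$ compatible with these matchings. Each summand is a complete contraction of the unit tensors $\tau_{o^1},\dots,\tau_{o^q}$ in which no tensor is paired with itself. Its absolute value is at most $1$: merge two tensors at a time along all their shared indices, and apply Cauchy–Schwarz.

The number of summands factors over the links. A marked edge contributes $(q-1)!!\le q^{q/2}$. A marked–unmarked edge contributes at most $(q-1)!!\,n^{q/2}\le(qn)^{q/2}$. For a path, let $\xi,\xi'$ be independent standard Gaussian vectors in $\mathbb R^n$. By Wick's formula again, the path contributes at most
$$\mathbb E\langle\xi,\xi'\rangle^q=(q-1)!!\;n(n+2)\cdots(n+q-2)\le\big(q(n+q)\big)^{q/2}.$$
Taking $q$-th roots and including the powers of $\rho$ in (11), the links contribute the following factors.

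| Link | Vertices | Factor |
|---|---|---|
| marked edge | 2 | $\rho\sqrt q\le\gamma^{1/2}$ |
| path, regime (I) | 3 | $\rho^2\sqrt{q(n+q)}\le2\gamma$ |
| marked–unmarked edge, regime (II) | 2 | $\rho^{3/2}\sqrt{qn}\le\gamma^{1/2}$ |

Together they contribute at most $C\gamma^{(|M_1|+|O|)/4}$. Also $\gamma^{|U|/2}\le\gamma^{(|U|+|M_2|)/4}$, and $n^R2^{-b}$ is negligible. So (11) gives $\|f_M\|_2\le C\gamma^{r/4}$. Summing over $M$ completes the proof. ∎

#### B.4.4 Proof of Lemma 5

All sums and products below are over $u\in\overline H\setminus U_0$. For complex $t$ with $|t|=\gamma^{-1/4}$, put
$$\Lambda(t)=\mathbb E_\mu\Big[\psi\prod_u(1+t\sigma_uz_u)\Big].$$
The sum in the lemma is the coefficient of $t^j$. Let $x,x'\sim\mu$ be independent, and put $z'_u=z_u(x')$. Then
$$\mathbb E_{\pi_W}|\Lambda(t)|^2\le\mathbb E_{x,x'}\prod_u|1+a_u+c_u|,\qquad a_u=\rho_u(tz_u+\bar tz'_u),\quad c_u=\rho_u|t|^2z_uz'_u.$$
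Both $a_u$ and $c_u$ are uniformly $o(1)$. Since $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$,
$$|1+a_u+c_u|\le(1+c_u)\exp\big(\operatorname{Re}a_u+C|a_u|^2+C|a_uc_u|\big).$$
The quadratic terms sum to at most $Cn\rho^2|t|^3\le C$.

For fixed colors, $\rho_uz_u/\rho$ is a bounded linear combination of nonconstant characters, because $\rho_u$ depends on pairs in $\Phi$ and $z_u$ on pairs outside $\Phi$. Lemma 2, with $T=W\cup U_0$, gives $|\sum_u\rho_uz_u|\le C\gamma$. Hence $\sum_u\operatorname{Re}a_u\le C$.

Lemma 1(3), with the density bound for $\partial W\setminus\Phi$, now yields
$$\mathbb E_{\pi_W}|\Lambda(t)|^2\le C\sum_U|t|^{2|U|}\rho_U(\mathbb E_\mu z_U)^2\le C\sum_{j\ge0}(C\rho b|t|^2)^j\le C,$$
since $\rho b|t|^2\le\gamma^{1/2}$. Average over the circle $|t|=\gamma^{-1/4}$. By Parseval's identity, the coefficient of $t^j$ has $L^2(\pi_W)$ norm at most $C\gamma^{j/4}$. ∎
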